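\documentclass[twoside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\usepackage{indentfirst}
\usepackage{sectsty}
\sectionfont{\centering}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ox}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ov}{\overline}
\newcommand{\op}{\operatorname}
\newcommand{\Br}{\op{Br}}
\newcommand{\inv}{\op{inv}}
\newcommand{\Spec}{\op{Spec}}
\newcommand{\Frob}{\op{Frob}}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
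\newtheorem{parag}[subsubsection]{}
\numberwithin{equation}{subsubsection}

\title{Symbols and a Hasse principle in the top $p$-primary\\
cohomology of $p$-adic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$ and $F$ a function field in $d$
variables over $K$. We prove that every class in $H^{d+2}(F,\Z/p(d+1))$ is a
symbol. More precisely, any finite family of such classes can be written as
$\chi_i\cup\{f_0,\dots,f_d\}$, with characters $\chi_i$ and with the same
functions $f_0,\dots,f_d$. The main step is a Hasse principle: a class in
$H^{d+2}(F,\Z/p^r(d+1))$ which vanishes at all discrete valuations of $F$ is
zero. This establishes, in top degree and in every dimension, the $p$-primary
part of Kato's conjecture for regular proper schemes over the ring of integers
of $K$. Resolution of singularities is not assumed.
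\end{abstract}

\tableofcontents

\section{Introduction}

\begingroup
\renewcommand{\thesubsection}{\thesection}
\setcounter{subsubsection}{0}

\begin{parag}
A Brauer class over a global field is determined by its local invariants, and it
is the class of a cyclic algebra. Let $K$ be a finite extension of $\Q_p$ and $F$
a function field in $d\ge 1$ variables over $K$. The group which corresponds to
the Brauer group is the top cohomology group $H^{d+2}(F,\Z/n(d+1))$, and both
statements have natural analogues for it.

The first one is part of a conjecture of Kato (\cite{Kato86} \S5). For a regular
scheme $\calX$, proper and flat over the ring of integers of $K$ and with function
field $F$, he predicted the exactness of a complex which begins with
\[
0\ra H^{d+2}(F,\Z/n(d+1))\ra
\bigoplus_{x\in\calX^{(1)}}H^{d+1}(\kappa(x),\Z/n(d))\ra\cdots,
\]
and he proved it for $d=1$. Jannsen and Saito \cite{JS} obtained results on the
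last few terms of the complex, for semistable schemes. Kerz and Saito \cite{KS}
proved the conjecture for $n$ prime to $p$, using Gabber's alterations of degree
prime to a given $\ell\ne p$ in place of resolution of singularities. Such
alterations are not available for $\ell=p$ and, to our knowledge, the $p$-primary
part has remained open in arbitrary dimension, even at the first term.

The second statement says that every class is a symbol. For $d=1$ and coefficients
$\Z/\ell$, with $\mu_\ell\subset K$, this was proved by Parimala and Suresh
\cite{PS} when $\ell\ne p$, and by Suresh \cite{Suresh} for every prime $\ell$.
For $\ell=2$ and any $d$, it follows from Leep's computation of the $u$-invariant
of $F$ \cite{Leep}. In this article, we prove both statements at the prime $p$,
for every $p$ and every $d$.
\end{parag}

\begin{parag}
We call \emph{flag} of $F$ a valuation $\nu$ extending the $p$-adic valuation of
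$K$, with finite residue field and with value group $\Z^{d+1}$ ordered
lexicographically. By Kato's higher local class field theory, a flag defines an
invariant
\[
c_\nu:H^{d+2}(F,\Z/p^r(d+1))\ra\Z/p^r .
\]
\end{parag}

\begin{theorem}[\ref{hasse}]
Let $r\ge1$ and $\xi\in H^{d+2}(F,\Z/p^r(d+1))$. If $c_\nu(\xi)=0$ for all flags
$\nu$, then $\xi=0$. In particular, $\xi=0$ if it vanishes over the completion of
$F$ at every discrete valuation.
\end{theorem}

\begin{corollary}[\ref{katotop}]
For every $d$ and $r$, Kato's complex of $\calX$ with coefficients $\Z/p^r$ is
exact at its first term.
\end{corollary}

\begin{parag}
In section 3, we prove the Hasse principle for classes with coefficients in $\Z_p$
(\ref{rational}). There the degree of an alteration does no harm, and we can use
de Jong's theorem together with a weight argument. What remains is a question of
divisibility: if all the invariants of such a class $\zeta$ are divisible by
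$p^r$, is $\zeta$ divisible by $p^r$?

In section 4, we study the function $\nu\mapsto c_\nu(\zeta)$ on the space of
valuations of $F$. We find functions $f_0,\dots,f_d$ whose values form a basis of
the value group of every flag in its support (\ref{unimodular}). The function is
then described by finitely many $p$-adic integers, attached to closed points of a
projective model of $F$ (\ref{model}). This model may be arbitrarily singular.
\end{parag}

\begin{parag}
In section 5, we map the model to $\PP^1$. We realize these $p$-adic integers,
divided by $p^r$, as Frobenius values of a $\Z_p$-valued character $\chi$ of the
special fiber of $\PP^1$, ramified at a single point $P$. Such characters exist by
Artin--Schreier--Witt theory, and this is where the argument is specific to the
prime $p$. Outside the residue disc of $P$, the class
$\chi\cup\{f_0,\dots,f_d\}$ has the invariants required of $\zeta/p^r$. We prove
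that it vanishes on the boundary of the disc (\ref{key}), so that it can be
extended by zero. The singularities of the model never have to be examined.

In section 6, we reduce modulo $p$ and extend the character itself into the disc,
in such a way that no new invariant appears (\ref{cut}). This gives the following
result.
\end{parag}

\begin{theorem}[\ref{symbols}]
Let $\xi_1,\dots,\xi_l\in H^{d+2}(F,\Z/p(d+1))$. There exist
$f_0,\dots,f_d\in F^*$ and $\chi_1,\dots,\chi_l\in H^1(F,\Z/p)$ such that
$\xi_i=\chi_i\cup\{f_0,\dots,f_d\}$ for all $i$.
\end{theorem}

\begin{parag}
Several ingredients come from earlier work. The use of weights, and of divisors
which meet the boundary curves irreducibly, is due to Jannsen and Saito
(\cite{Jannsen}, \cite{JS}). Over a $p$-adic field, the combinatorial description
of Galois invariants used in section 3 is due to Berkovich \cite{Berkovich}; see
also \cite{Wu}. Choosing all entries of a symbol but one, and finding the last by
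class field theory on the special fiber, is the method of \cite{PS}, and Kummer
lifts of Artin--Schreier characters appear in this context in \cite{Suresh}. Our
gluing along a residue disc is in the spirit of \cite{HHK}. We do not prove the
exactness of Kato's complex at its other terms, and we prove the statement on
symbols only modulo $p$.
\end{parag}

\endgroup

\section{Notations and conventions}

\begingroup
\renewcommand{\thesubsection}{\thesection}
\setcounter{subsubsection}{0}

\begin{parag}
The field $K$ is a finite extension of $\Q_p$, with ring of integers $\Ox$,
uniformizer $\pi$ and residue field $\FF$. The field $F$ is finitely generated over
$K$, of transcendence degree $d\ge1$. An \emph{affine open of $F$} is a smooth
integral affine $K$-scheme with function field $F$. A \emph{model of $F$} is an
integral scheme, projective and flat over $\Ox$, with function field $F$.
\end{parag}

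\begin{parag}
Cohomology is \'etale cohomology, and $G_L$ is the absolute Galois group of a field
$L$. We set $\Lambda_r=\Z/p^r$. In characteristic $p$, $\Lambda_r(q)$ means
$W_r\Omega^q_{\log}[-q]$. We write $(a)$ for the Kummer class of a unit $a$,
$\{a_1,\dots,a_q\}$ for $(a_1)\cup\dots\cup(a_q)$, and $(\chi,a)$ for the Brauer
class $\chi\cup(a)$. For $f=(f_0,\dots,f_d)$ and $a\in\Z^{d+1}$, we set
$\{f\}=\{f_0,\dots,f_d\}$ and $f^a=\prod f_i^{a_i}$.
\end{parag}

\begin{parag}
For a $K$-scheme $X$, we set
\[
T_r(X)=H^{d+2}(X,\Lambda_r(d+1)),\qquad T(X)=\varprojlim_rT_r(X).
\]
We denote by $T_F$ the colimit of the groups $T(U)$ over the affine opens $U$ of
$F$.
\end{parag}

\begin{parag}
Unless it is called discrete, a valuation on an extension $L$ of $K$ is assumed to
extend the $p$-adic valuation. We denote by $\Gamma_v$, $\kappa(v)$ and $L_v$ the
value group, the residue field and the \emph{henselization} of $v$. The set of
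valuations of $L$ carries the constructible topology, generated by the sets
$\{v(g)\ge0\}$ and their complements. It is compact and totally disconnected. By
Abhyankar's inequality, a valuation of $F$ has rational rank at most $d+1$. In case
of equality, its value group is finitely generated and its residue field is finite.
Its center on a model is then a closed point. Having a given closed point as center
is an open condition, so a compact set of such valuations has finitely many centers
on any model.
\end{parag}

\endgroup

\section{Generalities on flags and semistable pairs}

\subsection{Invariants at flags}

\begin{parag}\label{kato}
A $0$-local field is a finite field. An $n$-local field is the fraction field of an
excellent henselian discrete valuation ring whose residue field is $(n-1)$-local.
We use the following results of Kato (\cite{KatoLCFT}, \cite{Kato86} \S1; see also
\cite{Saito} for henselian fields).
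\begin{enumerate}
\item If $L$ is $n$-local, the composition of the residue maps is an isomorphism
$\inv:H^{n+1}(L,\Lambda_r(n))\ra\Lambda_r$, compatible with corestriction. If $L$
has characteristic $0$, its $p$-cohomological dimension is $n+1$.
\item If $L$ is $2$-local and $\beta\in\Br(L)[p]$ is nonzero, there exists
$w\in L^*$ such that $\beta\cup(w)\ne0$.
\item On a scheme of finite type over $\Ox$, and on its henselizations, the residue
maps form a complex.
\end{enumerate}
\end{parag}

\begin{parag}\label{flags}
A \emph{flag} of $F$ is a valuation $\nu$ with value group $\Z^{d+1}$, ordered
lexicographically. The field $F_\nu$ is $(d+1)$-local, so we get maps
$c_\nu:T_r(F)\ra\Lambda_r$ and $c_\nu:T_F\ra\Z_p$. If $\nu'$ extends $\nu$ to a
finite extension $F'$, then
\begin{equation}\label{res}
c_{\nu'}(\zeta)=[F'_{\nu'}:F_\nu]\,c_\nu(\zeta).
\end{equation}
The degree in this formula is the product of the ramification index and the residue
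degree, since the successive discrete valuation rings are excellent.

For $f\in(F^*)^{d+1}$, let $\det\nu(f)\in\Z$ be the determinant of the vectors
$\nu(f_0),\dots,\nu(f_d)$. Let $\chi$ be a character of $G_{\kappa(\nu)}$, seen as
a character of $G_{F_\nu}$. Then $(\chi,u)=0$ for every unit $u$ of the valuation
ring, because the Brauer group of a finite field is zero. Hence, after fixing the
sign of $c_\nu$ once and for all,
\begin{equation}\label{tame}
c_\nu(\chi\cup\{f\})=\chi(\Frob_\nu)\det\nu(f).
\end{equation}

A \emph{subflag} is a valuation $\gamma$ of $F$ with value group $\Z^d$, ordered
lexicographically, whose residue field is a global field. Composing $\gamma$ with a
place $w$ of $\kappa(\gamma)$ gives a flag $\gamma w$. For $\xi\in T_r(F)$, the
$c_{\gamma w}(\xi)$ are the local invariants of a class in $\Br(\kappa(\gamma))$.
Thus
\begin{equation}\label{recip}
\sum_wc_{\gamma w}(\xi)=0.
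\end{equation}
\end{parag}

\begin{lemma}\label{duality}
Let $L$ be an $n$-local field containing $K$ and $X$ a smooth affine $L$-scheme of
pure dimension $m=d+1-n$.
\begin{enumerate}
\item For a finite $\Lambda_r[G_L]$-module $M$, the group $H^{n+1}(L,M(n))$ is the
group of coinvariants $M_{G_L}$.
\item The $\Z_p$-module $T(X)$ is finitely generated, $T(X)/p^r=T_r(X)$, and
$T(X)\otimes\Q$ is dual to $H^m_c(X_{\ov L},\Q_p)^{G_L}$.
\item A torsion element of $T(X)$ vanishes in $T(X')$ for some dense open
$X'\subset X$.
\end{enumerate}
In particular, $T_F$ is torsion free and $T_F/p^r=T_r(F)$.
\end{lemma}

\begin{proof}
The projection $M\ra M_{G_L}$ and $\inv$ define a map
$H^{n+1}(L,M(n))\ra M_{G_L}$. Both sides are right exact in $M$, and the map is
bijective for permutation modules by \ref{kato} (1). This proves (1). By Artin
vanishing and the Hochschild--Serre spectral sequence,
\[
T_r(X)=H^{n+1}\big(L,H^m(X_{\ov L},\Lambda_r(d+1))\big)
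=H^m(X_{\ov L},\Z_p(m))_{G_L}/p^r,
\]
and (2) follows from Poincar\'e duality.

Let $\mu=(\mu_r)\in T(X)$ be killed by $p^a$. Let
$B_r\subset H^{d+1}(X,\Lambda_a(d+1))$ be the preimage of $\mu_r$ under the
Bockstein map of $0\ra\Lambda_r\ra\Lambda_{r+a}\ra\Lambda_a\ra0$. It is not empty,
since $p^a\mu_{r+a}=0$. The $B_r$ form a decreasing sequence of cosets of subgroups
of index at most $|T_r(X)[p^a]|$, which is bounded. They therefore have a common
element. By the norm residue theorem \cite{Voevodsky}, this element is a sum of
symbols of units on a dense open $X'$, and all its Bockstein images vanish on $X'$.
\end{proof}

\subsection{Semistable pairs}

\begin{parag}\label{pairs}
Let $L$ be a henselian discretely valued field of characteristic $0$, with residue
field $\kappa$ of characteristic $p$. A \emph{semistable pair} over $L$ consists of
a projective $\Ox_L$-scheme $Y$ and a horizontal divisor $D$ such that
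$(Y,Y_\kappa\cup D)$ is strictly semistable (\cite{deJong} 6.3). Thus $Y$ is
regular, the \emph{boundary} $Y_\kappa\cup D$ has strict normal crossings, and $Y$
and the intersections of components of $D$ are strictly semistable over $\Ox_L$.

A \emph{stratum} is an intersection of boundary components, at least one of which
lies in $Y_\kappa$. It is smooth and projective over $\kappa$. A \emph{vertex} is a
point of a stratum of dimension $0$. At a vertex, the local equations of the
boundary components form a regular system of parameters. We set
$Y^\circ=Y_L\setminus D$ and, for a closed point $y$,
$Y^\circ_{(y)}=Y^\circ\times_Y\Spec\Ox^h_{Y,y}$.

A \emph{semistable alteration} of a smooth affine $L$-scheme $X$ of pure dimension
$m$ is a proper surjective morphism $Y^\circ\ra X$, where $(Y,D)$ is a finite
disjoint union of semistable pairs of relative dimension $m$ over finite extensions
of $L$. It exists when $L$ is complete (\cite{deJong} 6.5). For a small enough
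affine open of $F$, we may take $Y$ connected and dominating any given model.
\end{parag}

\begin{proposition}\label{invcycles}
Let $(Y,D)$ be a semistable pair over $L$. The specialization map
\[
H^i_c((Y\setminus D)_{\ov\kappa},\Q_p)\ra H^i_c(Y^\circ_{\ov L},\Q_p)
\]
is an isomorphism onto the invariants of the inertia group.
\end{proposition}

\begin{proof}
This is a form of the $p$-adic invariant cycle theorem (\cite{Berkovich},
\cite{Wu}). We give the argument, as we need it for imperfect $\kappa$. The image
is contained in the invariants. Extend $\Ox_L$ to a complete discrete valuation
ring with the same uniformizer and residue field $\ov\kappa$. This changes neither
cohomology group and can only enlarge the invariants. We may thus assume that $L$
is complete and $\kappa$ algebraically closed.

Let $V$ be a semistable representation of $G_L$ such that
$\op{Fil}^0D_{\mathrm{dR}}(V)=D_{\mathrm{dR}}(V)$. The slopes of
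$D_{\mathrm{st}}(V)$ are nonnegative, so the monodromy operator vanishes on
$D_{\mathrm{st}}(V)^{\varphi=1}$ and $V^{G_L}=D_{\mathrm{st}}(V)^{\varphi=1}$. By
the Dieudonn\'e--Manin classification, $V\mapsto V^{G_L}$ is exact on such
representations.

Suppose that $D$ is empty. By \cite{Tsuji}, $V=H^i(Y_{\ov L},\Q_p)$ is such a
representation, and $D_{\mathrm{st}}(V)$ is the rational Hyodo--Kato cohomology
$H^i_{\mathrm{HK}}$ of $Y_\kappa$. On the terms of positive degree of the
logarithmic de Rham--Witt complex \cite{HK}, $\varphi$ is divisible by $p$ and
$1-\varphi$ is invertible. The Artin--Schreier--Witt sequence then gives
$H^i(Y_\kappa,\Q_p)=(H^i_{\mathrm{HK}})^{\varphi=1}$. Hence $H^i(Y_\kappa,\Q_p)$
and $V^{G_L}$ have the same dimension, and it suffices to prove injectivity. The
unit of the $p$-complete algebra $A\Omega$ of \cite{CK} induces a map from
$H^i(Y_\kappa,\Q_p)$ to $H^i_{A_{\inf}}[1/p]$. Its compositions with the \'etale and
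the crystalline comparison maps (\cite{CK} 2.3 and 5.43) are the specialization map
and the inclusion in $H^i_{\mathrm{HK}}$. The module $H^i_{A_{\inf}}[1/p]$ is free
over $A_{\inf}[1/p]$ (\cite{CK} 7.4), so the \'etale comparison map, which is a
localization, is injective on it. A class with zero specialization is therefore
zero in $H^i_{\mathrm{HK}}$, hence zero.

In general, both sides are abutments of spectral sequences whose initial terms are
the cohomology groups of $Y$ and of the intersections of components of $D$. By the
previous case and the exactness of invariants, specialization identifies each term
of the first spectral sequence with the invariants of the corresponding term of the
second. The assertion follows by induction on the length of the filtrations.
\end{proof}

\begin{definition}
A semistable pair is \emph{pure} if, for every stratum $Z$ and every $b>0$, the
representation $H^b(Z_{\ov\kappa},\Q_p)$ of $G_\kappa$ has no nonzero trivial
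subquotient.
\end{definition}

\begin{parag}\label{pure}
If $\kappa$ is finite, every semistable pair is pure. Indeed, the eigenvalues of
Frobenius on $H^b(Z_{\ov\kappa},\Q_p)$ occur in crystalline cohomology, so they have
weight $b$ \cite{KM}. Suppose now that $\kappa$ is a global field. Each stratum
spreads out to a smooth projective family over an open curve. After shrinking the
curve, the higher direct images of $\Z/p$ are locally constant, hence so are those
of every $\Lambda_r$. By proper base change, for all but finitely many places $w$ of
$\kappa$, the pair becomes pure over the unramified extension of $L$ whose residue
field is the henselization of $\kappa$ at $w$.
\end{parag}

\begin{proposition}\label{criterion}
Let $L$ be an $n$-local field containing $K$, whose first residue field has
characteristic $p$. Let $X$ be a smooth affine $L$-scheme of pure dimension
$m=d+1-n$ and $Y^\circ\ra X$ a pure semistable alteration. If $\zeta\in T(X)$
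vanishes in $T(Y^\circ_{(y)})$ for every vertex $y$, then $\zeta$ is torsion.
\end{proposition}

\begin{proof}
We may assume that $X$ and $Y$ are connected. Denote by $i:Y_0\ra Y$ the special
fiber of the semistable pair, and by $j:Y\setminus D\ra Y$ and $g:Y^\circ\ra Y$ the
open immersions. The sheaf $i^*j_!\Lambda_r$ has the usual resolution whose term of
degree $a$ is the sum of the constant sheaves on the strata of dimension $m-a$. Its
last term gives, for each vertex $y$, a class in $H^m(Y_0,i^*j_!\Lambda_r)$ with
support in $y$. By proper base change this is a class in $H^m(Y,j_!\Lambda_r)$. Let
$a_y\in H^m_c(Y^\circ,\Lambda_r)$ be its restriction. These classes are compatible
as $r$ varies.

By purity, in the spectral sequence of this resolution, only the groups $H^0$ of
the strata have trivial subquotients. These groups are permutation representations,
hence semisimple. Together with \ref{invcycles}, this shows that the images of the
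$a_y$ span $H^m_c(Y^\circ\otimes_L\ov L,\Q_p)^{G_L}$.

The product $a_y\cup\zeta$ is the restriction to the generic fiber of a class in
\[
H^{m+d+2}\big(Y,j_!\Lambda_r\otimes Rg_*\Lambda_r(d+1)\big)
=H^{m+d+2}\big(Y_0,i^*j_!\Lambda_r\otimes i^*Rg_*\Lambda_r(d+1)\big).
\]
On the right, it comes from a class with support in $y$. By excision, the latter
depends only on the restriction of $\zeta$ to $Y^\circ_{(y)}$, so it is zero. It
follows that the pullback of $\zeta$ is orthogonal to the pullback of every
$a\in H^m_c(X_{\ov L},\Q_p)^{G_L}$. Pulling back multiplies the pairing by the
degree of the alteration. We conclude by \ref{duality} (2).
\end{proof}

\subsection{The Hasse principle with \texorpdfstring{$\Z_p$}{Zp}-coefficients}

\begin{lemma}\label{local}
Let $(Y,D)$ be a semistable pair of relative dimension $d$ over a finite extension
of $K$, and $y$ a closed point of $Y$. If $y$ is not a vertex, then
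$T_r(Y^\circ_{(y)})=0$. If $y$ is a vertex, with boundary equations
$z=(z_0,\dots,z_d)$, then $T_r(Y^\circ_{(y)})$ is a free $\Lambda_r$-module with
basis $\chi_y\cup\{z\}$, where $\chi_y$ is the character of $G_{\kappa(y)}$ sending
Frobenius to $1$.
\end{lemma}

\begin{proof}
Let $\widetilde Y$ be defined as $Y^\circ_{(y)}$, with the strict henselization. It
is a limit of affine schemes of dimension $d$ over a field of cohomological
dimension $1$, so $H^{d+2}(\widetilde Y,\Lambda_r(d+1))=0$. The groups
$H^q(\widetilde Y,\Lambda_r(q))$ are generated by symbols of units. For empty $D$,
this is a theorem of Hyodo (\cite{Hyodo} 1.6). The general case follows from the
Gysin sequence, by induction on the number of components of $D$, since the units
which occur on a component of $D$ can be lifted.

By the Hochschild--Serre spectral sequence, $T_r(Y^\circ_{(y)})$ is the group of
Frobenius coinvariants of $H^{d+1}(\widetilde Y,\Lambda_r(d+1))$. It is thus
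generated by corestrictions of classes $\chi_{y'}\cup\{u_0,\dots,u_d\}$, defined
over finite \'etale local extensions $R'$ of $\Ox^h_{Y,y}$. Each $u_i$ is the
product of a unit of $R'$ and a monomial in the boundary equations. We have
$(\chi_{y'},u)=0$ for $u\in R'^*$, and $\{z_i,z_i\}=\{-1,z_i\}$. Hence these
classes vanish if $y$ is not a vertex, and their corestrictions are multiples of
$\chi_y\cup\{z\}$ otherwise. By \eqref{tame}, the last class has invariant $\pm1$
at the flag defined by $z$.
\end{proof}

\begin{corollary}\label{rational}
If $\zeta\in T_F$ and $c_\nu(\zeta)=0$ for all flags $\nu$, then $\zeta=0$.
\end{corollary}

\begin{proof}
Choose an affine open $U$ on which $\zeta$ is defined and a semistable alteration
of $U$. By \eqref{res} and \ref{local}, $\zeta$ vanishes on every $Y^\circ_{(y)}$.
It is torsion by \ref{pure} and \ref{criterion}, hence zero by \ref{duality}.
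\end{proof}

\section{The invariants of a class}

\subsection{Local constancy}

\begin{parag}\label{monomial}
Let $\zeta\in T(U)$, for an affine open $U$ of $F$. Let $Y^\circ\ra U$ be a
connected semistable alteration, with function field $F'$, and let $y$ be a vertex
with boundary equations $z$. Every element of $\Ox_{Y,y}$ is a finite sum of
distinct monomials in $z$ with unit coefficients. Indeed, expand it as a series in
$z$, with coefficients in a set of representatives of $\kappa(y)$ containing $0$.
Let $I$ be the ideal generated by the monomials which occur. By Krull's theorem, the
element is congruent modulo $\mathfrak m_yI$ to the sum of its finitely many minimal
terms.

Call a valuation of $F'$ \emph{monomial} if it is centered at a vertex $y$ and the
values of $z_0,\dots,z_d$ are linearly independent. By the above, these values form
a basis of the value group, the residue field is $\kappa(y)$, and the valuation is
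determined by $y$ and by the order that it induces on the monomials. The monomial
valuations form a compact set. By \eqref{res}, \eqref{tame} and \ref{local}, a flag
$\nu$ such that $c_\nu(\zeta)\ne0$ is the restriction of a monomial valuation. These
flags therefore lie in a compact set of valuations of rational rank $d+1$.
\end{parag}

\begin{lemma}\label{constancy}
Let $\zeta\in T_F$, let $w$ be a valuation of $F$ of rational rank $d+1$, and let
$e=(e_0,\dots,e_d)$ be elements of $F^*$ whose values form a basis of $\Gamma_w$.
Let $b\in F$ be a unit at $w$ whose residue generates $\kappa(w)$ over $\FF$. There
exist an open and closed neighborhood $N$ of $w$ and $\lambda\in\Q_p$ such that, for
every flag $\nu\in N$:
\begin{enumerate}
\item $c_\nu(\zeta)=\lambda\det\nu(e)$.
\item If $\det\nu(e)\ne0$, then $\det\nu(e)=\pm1$, and $b$ is a unit at $\nu$ whose
residue generates $\kappa(\nu)$ over $\FF$.
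\end{enumerate}
\end{lemma}

\begin{proof}
Take $U$ and $Y$ as in \ref{monomial}, with the $e_i$ invertible on $U$. An
extension $w'$ of $w$ to $F'$ is monomial at some vertex $y$. At $y$, each $e_i$ is
the product of a unit and a monomial in $z$, and the matrix $A$ of exponents has
nonzero determinant. Choose $b'\in\Ox_{Y,y}$ such that $w'(b-b')>0$. Let $N'$ be the
open and closed set of valuations $v'$ of $F'$ centered at $y$ such that
$v'(b-b')>0$. Set $\delta=[F'_{w'}:F_w]$. By the fundamental inequality,
\begin{equation}\label{fund}
\delta\ge|\det A|\cdot[\kappa(y):\kappa(w)].
\end{equation}

Choose $\alpha\in F'$ with residue $1$ at $w'$ and residue $0$ at the other
extensions of $w$. Its characteristic polynomial over $F$ reduces at $w$ to
$(X-1)^\delta X^{[F':F]-\delta}$. The same holds at all valuations of an open and
closed neighborhood $N$ of $w$. The valuations of $F'$ which lie outside $N'$ and at
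which $\alpha$ has residue $1$ form a compact set, and none of them extends $w$.
After shrinking $N$, none of them extends an element of $N$. Hence, for a flag
$\nu\in N$, the extensions of $\nu$ at which $\alpha$ has residue $1$ lie in $N'$,
and their local degrees add up to $\delta$. Let $\nu'$ be one of them.

If $\det\nu(e)=0$, then $\det\nu'(z)=0$, and $c_\nu(\zeta)=0$ by \ref{local}. Suppose
that $\det\nu(e)\ne0$. Then $\nu'$ is monomial and the order that it induces on the
monomials is determined by $\nu$. It is therefore unique, and its local degree is
$\delta$. Its ramification index is $|\det A|/|\det\nu(e)|$. Its residue degree is
at most $[\kappa(y):\kappa(w)]$, with equality only if the residue of $b$ generates
$\kappa(\nu)$. Comparing with \eqref{fund}, we get (2). Finally, write
$\zeta=\lambda_y\,\chi_y\cup\{z\}$ on $Y^\circ_{(y)}$. Then
\[
\delta\,c_\nu(\zeta)=\lambda_y\det\nu'(z)=\lambda_y\op{sgn}(\det A)\det\nu(e),
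\]
which gives (1).
\end{proof}

\subsection{Adapted symbols and models}

\begin{proposition}\label{unimodular}
Let $\zeta_1,\dots,\zeta_l\in T_F$. There exists $f\in(F^*)^{d+1}$ such that
$\det\nu(f)=\pm1$ for every flag $\nu$ at which some $c_\nu(\zeta_i)$ is nonzero.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of these flags. By \ref{monomial} and \ref{constancy}, there
exist $g_1,\dots,g_n\in F^*$ whose values generate $\Gamma_\nu$ for every
$\nu\in\Sigma$. Independence of values is a closed condition, so the values of the
$g_i$ have rank $d+1$ on the closure $\ov\Sigma$. The kernel of
$\Z^n\ra\Gamma_w$, $a\mapsto w(g^a)$, is saturated and can only grow near a given
$w$. It is hence locally constant on $\ov\Sigma$. Its orthogonal
$L_w\subset\R^n$, which has dimension $d+1$, therefore takes finitely many values.

Choose a smooth complete fan in $\R^n$ such that each $L_w$ is a union of cones, and
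let $\Delta$ be its barycentric subdivision, which is again smooth. The rays of
$\Delta$ correspond to the nonzero cones of the first fan. On the toric scheme
$X_\Delta$ over $\Ox$, let $D_i$ be the sum of the divisors attached in this way to
the cones of dimension $i+1$, for $0\le i\le d$. The $g_i$ define an $F$-point of the
torus, which extends to a morphism $\calX\ra X_\Delta$ from some model $\calX$.

Let $\nu\in\Sigma$. Its center on $X_\Delta$ lies in the orbit of a cone
$\sigma\subset L_\nu$. As $\nu$ vanishes on $\sigma^\perp$, this cone has dimension
$d+1$. It has exactly one ray belonging to each of $D_0,\dots,D_d$, and the primitive
vectors of its rays form a basis of $L_\nu\cap\Z^n$. Thus the values of local
equations of $D_0,\dots,D_d$ form a basis of $\Gamma_\nu$. The set $\Sigma$ has
finitely many centers on $\calX$, and the Picard group of a semilocal ring is
trivial. We can take for $f_i$ an equation of the pullback of $D_i$ at all these
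centers.
\end{proof}

\begin{definition}
Let $f\in(F^*)^{d+1}$ and let $\gamma$ be a subflag such that the $\gamma(f_i)$
generate a group of rank $d$. Let $a_\gamma\in\Z^{d+1}$ be the primitive vector,
unique up to sign, such that $\gamma(f^{a_\gamma})=0$, and let
$u_\gamma\in\kappa(\gamma)^*$ be the residue of $f^{a_\gamma}$. We say that $\gamma$
is \emph{essential} for $f$ if $u_\gamma$ is transcendental over $\FF$.
\end{definition}

\begin{parag}\label{hyp}
In the rest of this section and in subsection 5.1, we fix $\zeta\in T_F$, an integer
$s\ge0$ and $f\in(F^*)^{d+1}$, and we set $c(\nu)=p^{-s}c_\nu(\zeta)$. We assume:

\textbf{Hypothesis $(H)$}: for every flag $\nu$, we have $c(\nu)\in\Z_p$, and
$\det\nu(f)$ is prime to $p$ if $c(\nu)\ne0$.
\end{parag}

\begin{proposition}\label{model}
There exist a model $\calX$, a reduced closed subscheme $C$ of dimension $1$ of its
special fiber, a finite set $S$ of closed points of $C$ and elements
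$\lambda_x\in\Z_p$, for $x\in S$, with the following properties.
\begin{enumerate}
\item If $\nu$ is a flag and $\det\nu(f)\ne0$, then its center $x$ belongs to $S$,
$\kappa(\nu)=\kappa(x)$ and $c(\nu)=\lambda_x\det\nu(f)$.
\item The center of an essential subflag $\gamma$ belongs to $C$. If it is the
generic point of a curve $C_j\subset C$, then $u_\gamma$ belongs to the function
field of $C_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
The valuations at which the $f_i$ have independent values form a compact set. Apply
\ref{constancy} at each of them, and shrink $N$ so that each $f_i$ has the value of a
fixed monomial in $e$ throughout $N$. On the flags of $N$ with $\det\nu(f)\ne0$, the
ratio $c(\nu)/\det\nu(f)$ is then constant, and it lies in $\Z_p$ by $(H)$. Finitely
many sets $N$ cover the compact set, and each is defined by conditions on the signs
of the values of finitely many functions. Let $\calX_1$ be a model on which all these
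functions, and the corresponding elements $b$, define morphisms to $\PP^1$. Whether a
valuation belongs to a given $N$ depends only on its center on $\calX_1$. Hence (1)
holds on $\calX_1$, and on any model dominating it, for a suitable finite set $S$.

Choose a semistable alteration $Y$ dominating $\calX_1$ such that the $f_i$ are
invertible on $Y^\circ$. An extension of an essential subflag $\gamma$ is centered at
a point $y$ of the special fiber lying on at least $d$ boundary components. If there
are exactly $d$ of them, then $a_\gamma$ is determined by these components and
$f^{a_\gamma}$ is a unit at $y$. In that case $y$ is not closed, as $u_\gamma$ is
transcendental. Thus $y$ is a vertex or a generic point of a stratum of dimension $1$.
So the essential subflags have finitely many centers on $\calX_1$, and those whose
center is not closed give a finite set $\mathcal A$ of vectors $a_\gamma$.

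Let $\calX\subset\calX_1\times(\PP^1)^{\mathcal A}$ be the closure of the graph of
the functions $f^a$, $a\in\mathcal A$. Suppose that the center on $\calX$ of an
essential subflag $\gamma$ is not closed. Then either its center on $\calX_1$ is not
closed, or some $f^a$ with $a\in\mathcal A$ is a unit at $\gamma$. In both cases
$\pm a_\gamma\in\mathcal A$, so $f^{a_\gamma}$ is regular at the center. By the
previous argument applied to $\calX$, there are finitely many centers. We take for
$C$ any reduced closed subscheme of pure dimension $1$ of the special fiber which
contains them and $S$.
\end{proof}

\section{The Hasse principle}

\subsection{A character on the projective line}

\begin{parag}\label{kP}
Let $t\in F$ be transcendental over $K$ and set $k=K(t)$. Every flag of $F$ has a
center on $\PP^1_\Ox$, which is a closed point of $\PP^1_\FF$. For such a point $P$,
let $k_P$ be the henselization of $k$ at the composition of the Gauss valuation with
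the place $P$ of $\FF(t)$. It is a $2$-local field, which we think of as the boundary
of the residue disc of $P$. A character of $G_{\FF(t)}$ defines a character of
$G_{k_P}$, unramified for the Gauss valuation. If $t$ is regular on an affine open
$U$ of $F$ and $L$ is an extension of $k$, we set $U_L=U\times_{\PP^1_K}\Spec L$. It
is smooth and affine of dimension $d-1$ over $L$.
\end{parag}

\begin{proposition}\label{key}
Assume $(H)$. After replacing $K$ by an unramified extension $K'$ of degree prime to
$p$, and $F$ by $FK'$, there exist $t\in F$ transcendental over $K$ and infinitely
many closed points $P\in\mathbb A^1_\FF$ for which there is a character
$\chi\in H^1(\PP^1_\FF\setminus P,\Z_p)$ with the following properties.
\begin{enumerate}
\item If a flag $\nu$ is centered at $P$, then $c(\nu)=0$. Otherwise,
$c(\nu)=\chi(\Frob_\nu)\det\nu(f)$.
\item For every small enough affine open $U$ of $F$, we have $\chi\cup\{f\}=0$ in
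$T(U_{k_P})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\calX$, $C$, $S$ and $\lambda_x$ as in \ref{model}. Let $K'/K$ be unramified of
large prime degree. Then $F\otimes_KK'$ is a field. The properties of \ref{model}
remain true for the base changes of $\calX$, $C$ and $S$, with
$\lambda_{x'}=[\kappa(x'):\kappa(x)]\lambda_x$, and the number of geometric points of
$S$ is unchanged. We may thus assume that $S$ admits a closed immersion into
$\mathbb G_{m,\FF}$. Let $C_j$ be the irreducible components of $C$ and
$\widetilde C_j$ their normalizations.

\emph{Step 1: the function $t$.} Fix a projective embedding of $\calX$ and a
homogeneous form $g$ over $\Ox$ which vanishes at no point of $S$, at no singular
point of $C$ and on no $C_j$. Let $\tau_0$ be a rational function on $C$, invertible
at the generic points, at the singular points and on $S$, which induces a closed
immersion of $S$ into $\mathbb G_m$. Let $\mathfrak m$ be a modulus on
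$\coprod\widetilde C_j$, divisible by the conductor, whose support is the preimage of
$S$ and of the singular points. By Dirichlet's theorem for function fields, every ray
class of large enough degree contains a closed point. For $N\gg0$, we can therefore
find closed points $y_j\in\widetilde C_j$, outside $\mathfrak m$ and the zeros of $g$,
and a function $\tau_1\equiv1\bmod\mathfrak m$, such that
\[
\op{div}(\tau_0\tau_1)=\sum_jy_j-N\op{div}(g).
\]
Then $\tau_0\tau_1g^N$ is a section of $\Ox_C(N\deg g)$. For $N\gg0$, it lifts to a
form $h$ over $\Ox$. Set $t=h/g^N$. This defines a morphism to $\PP^1_\Ox$ on a
neighborhood of $C$, which is a closed immersion on $S$. It is not constant on $C_j$,
so $t$ is transcendental over $K$. The fiber of $\widetilde C_j\ra\PP^1_\FF$ over $0$
is the reduced point $y_j$. By Chebotarev's theorem, infinitely many closed points
$P\in\mathbb A^1_\FF\setminus t(S)$ have exactly one preimage in each
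$\widetilde C_j$.

\emph{Step 2: the point $P$ and the character $\chi$.} Let $U$ be an affine open on
which $t$ is regular and the $f_i$ are invertible. Let $E$ be the completion of $k$ at
the Gauss valuation and $Y^\circ\ra U_E$ a semistable alteration. Let $E_P$ be the
unramified algebraic extension of $E$ whose residue field is the henselization of
$\FF(t)$ at $P$. It is $2$-local and has the same absolute Galois group as $k_P$, so
$T(U_{k_P})=T(U_{E_P})$. By \ref{pure}, after excluding finitely many of the points
$P$ of Step 1, the base change of $Y$ to $E_P$ is pure.

The curve $\PP^1_\FF\setminus P$ is affine. By Artin--Schreier--Witt theory,
$H^1(\PP^1_\FF\setminus P,\Z_p)\ra H^1(t(S),\Z_p)$ is surjective. We choose $\chi$
such that $\chi(\Frob_{t(x)})=\lambda_x$ for all $x\in S$. Property (1) follows from
\ref{model} (1) if $\det\nu(f)\ne0$, and from $(H)$ otherwise.

\emph{Step 3: reciprocity.} Let $\gamma$ be an essential subflag centered at the
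generic point of $C_j$, and let $w_0$ be the unique place of $\FF(C_j)$ over $P$. We
claim that
\begin{equation}\label{invzero}
\inv_{w_0}(\chi,u_\gamma)=0\quad\text{in }\Z_p .
\end{equation}
For a place $w$ of $\kappa(\gamma)$, we have $\det(\gamma w)(f)=\epsilon\,w(u_\gamma)$,
where $\epsilon$ is a nonzero integer independent of $w$. By (1), $c(\gamma w)$ is zero
if $w$ lies over $P$, and equals $\epsilon\inv_w(\chi,u_\gamma)$ otherwise. By
\eqref{recip}, the invariants of $(\chi,u_\gamma)$ at the places not over $P$ add up to
zero. The same is then true for the places over $P$. By \ref{model} (2), the class
$(\chi,u_\gamma)$ comes from $\FF(C_j)$, so the latter sum is
$[\kappa(\gamma):\FF(C_j)]\inv_{w_0}(\chi,u_\gamma)$. As $\Z_p$ is torsion free, the
claim follows.

\emph{Step 4: vanishing on the boundary.} By \ref{criterion} and \ref{duality} (3), it
suffices to show that $\chi\cup\{f\}$ vanishes at every vertex of the base change of
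$Y$ to $E_P$. Indeed, as $k_P$ is algebraic over $k$, any dense open of $U_{k_P}$
contains the preimage of an affine open of $F$.

Let $R$ be the henselian local ring at such a vertex. It lies over a vertex $y$ of $Y$,
with boundary equations $z_1,\dots,z_d$. Its residue field is the henselization of the
global field $\kappa(y)$ at a place over $P$. Hence $\Br(R)=\Q/\Z$. Since $\chi$ takes
values in $\Z_p$, we have $(\chi,u)=0$ for every $u\in R^*$ whose residue is a root of
unity, in particular for $u=-1$. Modulo $p^r$, the product $\chi\cup\{u,u'\}$, for
$u,u'\in R^*$, factors in each variable through the same cyclic quotient of $R^*$. As
$\{u,u\}=\{-1,u\}$, it is identically zero.

Write each $f_i$ as the product of a unit at $y$ and a monomial in $z$. Let
$a\in\Z^{d+1}$ be the vector of signed maximal minors of the matrix of exponents, so
that $f^a$ is a unit. Expanding the symbol, we get
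\[
\chi\cup\{f\}=\pm(\chi,f^a)\cup\{z_1,\dots,z_d\}.
\]
This vanishes if the residue of $f^a$ is algebraic over $\FF$. Otherwise $a\ne0$, and
the valuation of rank $d$ defined by $z_1,\dots,z_d$ restricts to an essential subflag
$\gamma$ of $F$. The residue of $t$ at $\gamma$ is transcendental, and $t$ is defined
along $C$. So the center of $\gamma$ on $\calX$ is the generic point of some $C_j$. The
residue of $f^a$ is a power of $u_\gamma$, and $(\chi,f^a)=0$ in $\Br(R)$ by
\eqref{invzero}.
\end{proof}

\subsection{Gluing}

\begin{theorem}\label{hasse}
Let $\xi\in H^{d+2}(F,\Z/p^s(d+1))$. If $c_\nu(\xi)=0$ for all flags $\nu$, then
$\xi=0$. This is the case if $\xi$ vanishes over the completion of $F$ at every
discrete valuation.
\end{theorem}

\begin{proof}
The second assertion holds because $c_\nu$ factors through the residue map of the
discrete valuation underlying $\nu$. For the first, lift $\xi$ to $\zeta\in T_F$ and
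choose $f$ as in \ref{unimodular}. Then $(H)$ holds. Restriction to an extension of
degree prime to $p$ is injective on $T_s(F)$, so we may take $t$, $P$, $\chi$ and $U$
as in \ref{key}.

Fix $r\ge1$. Let $\calK$ be the restriction to $\PP^1_\FF$ of $Rt_*\Lambda_r(d+1)$,
where $t$ is seen as a morphism $U\ra\PP^1_\Ox$. By proper base change,
$R\Gamma(\PP^1_\FF,\calK)=R\Gamma(U,\Lambda_r(d+1))$. In particular, we have a class
\[
\chi\cup\{f\}\in H^{d+2}(\PP^1_\FF\setminus P,\calK).
\]
For a closed point $x$ of $\PP^1_\FF$, the cohomology of $\calK$ over the
henselization at $x$ is that of
$U_{(x)}=U\times_{\PP^1_\Ox}\Spec\Ox^h_{\PP^1_\Ox,x}$. Over the generic point of the
henselization at $P$, it is that of $U_{k_P}$. We get an exact Mayer--Vietoris sequence
\[
T_r(U)\ra H^{d+2}(\PP^1_\FF\setminus P,\calK)\oplus T_r(U_{(P)})\ra T_r(U_{k_P}).
\]
By \ref{key} (2), the pair $(\chi\cup\{f\},0)$ comes from some $\eta_r\in T_r(U)$. If a
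flag $\nu$ is centered at $x$, then $\Spec F_\nu\ra U$ factors through $U_{(x)}$. By
\eqref{tame} and \ref{key} (1), we have $c_\nu(\eta_r)\equiv c(\nu)\bmod p^r$ for all
$\nu$.

The classes $\eta_r\in T_r(U)$ with this last property form an inverse system of
nonempty finite sets. Hence there exists $\eta\in T(U)$ such that $c_\nu(\eta)=c(\nu)$
for all $\nu$. By \ref{rational}, $\zeta=p^s\eta$ in $T_F$, and so $\xi=0$.
\end{proof}

\begin{corollary}\label{katotop}
Let $\calX$ be a regular integral scheme, proper and flat over $\Ox$, with function
field $F$. The residue map
\[
H^{d+2}(F,\Z/p^r(d+1))\ra\bigoplus_{x\in\calX^{(1)}}H^{d+1}(\kappa(x),\Z/p^r(d))
\]
is injective.
\end{corollary}

\begin{proof}
By the norm residue theorem (\cite{Voevodsky}, and \cite{BK} in characteristic $p$),
the groups with $r=1$ are the $p$-torsion subgroups of the others. We may thus assume
that $r=1$. Let $\xi$ be in the kernel. By \ref{hasse}, it suffices to show that $\xi$
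has zero residue at the discrete valuation $v$ underlying any flag. This valuation is
divisorial. Its ring is hence obtained from the local ring of $\calX$ at its center by
finitely many quadratic transforms \cite{Abhyankar}. Let $R$ be one of the intermediate
regular local rings, of dimension at least $2$, and suppose that $\xi$ has zero residue
at all its primes of height one. By induction, it suffices to show that the residue
$\omega$ of $\xi$ along the exceptional divisor of the blow-up of $R$ is zero.

This divisor is a projective space over the residue field of $R$, and all the residues
of $\omega$ on it vanish by \ref{kato} (3). Write its function field as $\kappa(x)$, so
that $\omega$ has no residue on $\mathbb A^1_\kappa$. If $\kappa$ has characteristic
$0$, then $\omega$ comes from $H^{d+1}(\kappa,\Z/p(d))$. This group is zero, since
$\kappa$ has transcendence degree $d-2$ over $K$.

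Suppose that $\kappa$ has characteristic $p$. Then $\omega$ is a form of top degree $d$,
taken modulo the image of $1-\mathrm C$, where $\mathrm C$ is the Cartier operator.
Applying a power of $\mathrm C$, we may assume that it has simple poles on
$\PP^1_\kappa$. Its residues in Kato's complex are then the classes of its Poincar\'e
residues, up to sign \cite{JSS}. So the Poincar\'e residue at $Q\in\mathbb A^1_\kappa$
is $(1-\mathrm C)\eta_Q$ for some form $\eta_Q$. Choose a form $\eta$ with simple poles
on $\PP^1_\kappa$ and with residues $\eta_Q$ on $\mathbb A^1_\kappa$. Then
$\omega-(1-\mathrm C)\eta$ is a global section of a line bundle of degree $-1$, hence
zero.
\end{proof}

\section{Symbols}

\subsection{Extending a character into a residue disc}

\begin{parag}\label{onevar}
In this subsection, we assume that $\mu_p\subset K$ and we identify $\mu_p$ with
$\Z/p$. We set $k=K(t)$, and we fix a finite $\FF_p[G_k]$-module $M$ and a class
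$\vartheta\in H^2(k,M)$. For a closed point $P\in\mathbb A^1_\FF$, let
\[
N_P=\{h\in k_P^*\ :\ (h)\cup\vartheta=0\text{ in }H^3(k_P,M)\}.
\]
By \ref{duality} (1), this subgroup has finite index. Moreover, $h\in N_P$ if and only
if $\varphi(\vartheta)\cup(h)=0$ for all $G_{k_P}$-invariant linear forms
$\varphi:M\ra\Z/p$; here $\varphi(\vartheta)\in\Br(k_P)[p]$. The words \emph{unit},
\emph{order} and \emph{unramified}, applied to $k_P$, refer to the Gauss valuation.
\end{parag}

\begin{lemma}\label{orderone}
For all but finitely many $P$, the group $N_P$ contains an element of order $1$.
\end{lemma}

\begin{proof}
We have to show that $(\pi)\cup\vartheta=(u)\cup\vartheta$ for some unit $u$. By
duality, it suffices to prove the following, for $\beta=\varphi(\vartheta)$ as above:
if $\beta\cup(u)=0$ for all units $u$, then $\beta\cup(\pi)=0$. A generator $\beta_0$
of the $p$-torsion in the Brauer group of the residue field of $k_P$ is orthogonal to
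the units, and $\beta_0\cup(\pi)\ne0$. By \ref{kato} (2), such a $\beta$ is a multiple
of $\beta_0$. It is thus split by an unramified extension.

The form $\varphi$ and the class $\beta$ are defined over a finite unramified extension
$E_\varphi\subset k_P$ of the henselization of $k$ at the Gauss valuation, and
$E_\varphi$ depends only on $\varphi$. Over $E_\varphi$, we can write
$\beta=\beta_1+(\psi,\pi)$, where $\psi$ is an unramified character and $\beta_1$ is a
Brauer class of the residue field, which is a global field. There are finitely many
linear forms on $M$. After excluding finitely many $P$, all the classes $\beta_1$ which
arise in this way vanish at the places over $P$. Then $\beta=(\psi,\pi)$ over $k_P$, and
$\beta\cup(\pi)=\beta\cup(-1)=0$.
\end{proof}

\begin{lemma}\label{cut0}
Suppose that $P$ is the point $t=0$, that $G_{k_P}$ acts on $M$ through a $p$-group $G$,
and that $N_P$ contains an element of order prime to $p$. Let $g\in k^*\cap N_P$ be a
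unit. There exists $g'\in k^*$ such that, for every valuation $v$ of $k$:
\begin{enumerate}
\item If $v(t)\le0$, then $g'$ is a $p$th power in $k_v$.
\item If $v(t)>0$, then $(g')\cup\vartheta=(g)\cup\vartheta$ in $H^3(k_v,M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge1$, let $R_j$ be the henselization of $\Ox[t,x]$, where $x=\pi/t^j$, at the
maximal ideal $(t,x)$. It is regular of dimension $2$. Set $A_j=\Spec R_j[1/\pi]$. The
field $k_P$ is the union of the rings $R_j[1/\pi]$. By \ref{kato} (3), the invariants of
a class in $H^3(\op{Frac}R_j,\Z/p)$, at the flags given by the primes of height one of
$R_j$, add up to zero. The flag given by $(x)$ has henselization $k_P$.

\emph{Step 1: two auxiliary functions.} Let $\mathcal U\subset k_P^*$ be a finite set of
Kummer generators of the nonzero characters $G\ra\Z/p$. We first find $h_2\in N_P$, of
order prime to $p$, such that neither $h_2$ nor $h_1=gh_2$ is a norm from any
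$k_P(u^{1/p})$, $u\in\mathcal U$. If this extension is unramified, the condition is
automatic. Otherwise, its norm group has infinite index. Indeed, if the ramification
index is $p$, the residues of the norms of units are $p$th powers. If the residue
extension is inseparable, a norm which is $1$ modulo $\pi$ is $1$ modulo $\pi^2$. A group
is not a finite union of cosets of subgroups of infinite index, so $h_2$ exists.

By \ref{kato} (2), there are $w_{u,i}\in k_P^*$ such that $\{u,w_{u,i},h_i\}\ne0$. Let
$\mathcal B\subset\Br(k_P)[p]$ be the finite set formed by the classes $\{u,w_{u,i}\}$ and
the classes $\varphi(\vartheta)$ of \ref{onevar}. We may replace $h_2$ by an element of
$k^*$, without changing its order or the products $\beta\cup(h_2)$, $\beta\in\mathcal B$.
To see this, take $j$ such that $h_2$ is invertible on $A_j$ and every $\beta$ is defined
on $A_j$. For $u\in R_j^*$, the invariants of $\beta\cup(u)$ at $(x)$ and at $(t)$ are
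opposite. They vanish if $u\in1+x^nR_j$ or if $u\in1+t^nR_j$, for $n\gg0$, hence also if
$u\in1+(x^n,t^n)$. It remains to note that $\Ox[t,x]$ is dense in $R_j$.

Multiplying $h_2$ by a $p$th power of $k^*$, we may now assume that
\[
h_i=\pi^{-l}a_i/b_i\qquad(i=1,2).
\]
Here $a_i,b_i\in\Ox[t]$, $a_i$ is monic and congruent to a power of $t$ modulo $\pi$,
$b_i(0)\in\Ox^*$, and $l\ne p$ is an odd prime such that $\pi^l\in p^3\Ox$. In a henselian
valuation ring dominating $\Ox$, an element congruent to $1$ modulo $\pi^l$ is then a
$p$th power.

\emph{Step 2: the function $g'$.} Let $V\subset\mathbb A^1_K$ be a dense open on which $M$
is locally constant, $\vartheta$ is defined and $b_1b_2$ is invertible. The group
$H^3(V,M)$ is finite. Choose $j$ so large that:
\begin{itemize}
\item $A_j$ maps to $V$, and every class in $H^3(V,M)$ which vanishes over $k_P$ vanishes
on $A_j$.
\item The $u$ and the $w_{u,i}$ are invertible on $A_j$. The restriction of $M$ to $A_j$
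is given by a $G$-torsor, whose quotients of degree $p$ are the Kummer covers of the
$u\in\mathcal U$.
\end{itemize}
Let $m$ be a multiple of $p$, larger than $2jl$, $\deg b_i$ and $l\deg a_i$, such that $l$
divides neither of the integers $m_i=m+\deg a_i$. Set
\[
\psi_i=1+t^mh_i,\qquad g'=g\,\psi_2/\psi_1 .
\]
If $v(t)\le0$, then $(t^mh_i)^{-1}$ is divisible by $\pi^l$ at $v$, so $\psi_i/h_i$ is a
$p$th power in $k_v$. This proves (1). For the same reason, $\psi_i/h_i$ is a $p$th power
in $k_P$. If $jv(t)\ge v(\pi)$, then $t^mh_i$ is divisible by $\pi^l$ at $v$, so $\psi_i$
is a $p$th power in $k_v$ and (2) holds. Likewise, $\psi_i$ is a $p$th power at the flag
of $R_j$ given by $(t)$. The remaining valuations are those which dominate the local ring
of $\Ox[t,x]$ at $(t,x)$.

\emph{Step 3: the remaining valuations.} The zeros of $\psi_i$ on $V$ are those of
$\pi^lb_i+t^ma_i$. The Newton polygon of this polynomial is the segment from $(0,l)$ to
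$(m_i,0)$. It is therefore irreducible and, as $l/m_i<1/j$, it defines a single closed
point $Q_i$ of $A_j$. For $\beta\in\mathcal B$, the class $\beta\cup(\psi_i)$ can have
nonzero invariants only at $Q_i$ and at $(x)$. Thus
\[
\beta(Q_i)=0\quad\Longleftrightarrow\quad\beta\cup(h_i)=0\text{ over }k_P .
\]
Taking $\beta=\{u,w_{u,i}\}$, we see that no $u\in\mathcal U$ is a $p$th power at $Q_i$.
As $G$ is a $p$-group, the Galois group of $K(Q_i)$ maps onto $G$, and
$H^2(K(Q_i),M)=M_G$. Taking $\beta=\varphi(\vartheta)$, we then get $\vartheta(Q_i)=0$.

It follows that $(\psi_2/\psi_1)\cup\vartheta$ has no residue at $Q_1$ or $Q_2$, so it
comes from $H^3(V,M)$. Over $k_P$, it is equal to $-(g)\cup\vartheta=0$. By the choice of
$j$, it vanishes on $A_j$, hence over $k_v$ for all the remaining valuations $v$.
\end{proof}

\begin{proposition}\label{cut}
Suppose that $N_P$ contains an element of order prime to $p$, and let $g\in k^*\cap N_P$
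be a unit. There exists $\widetilde g\in k^*$ such that, for every valuation $v$ of $k$:
\begin{enumerate}
\item If $v$ is not centered at $P$, then $\widetilde g/g$ is a $p$th power in $k_v$.
\item If $v$ is centered at $P$, then $(\widetilde g)\cup\vartheta=0$ in $H^3(k_v,M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K_1/K$ be the unramified extension with residue field $\kappa(P)$, and let
$\tau\in K_1$ lift the value of $t$ at $P$. For $N$ prime to $p$, let $K'$ be the unramified
extension of degree $N$ of $K_1(\pi^{1/N})$, and set $k'=K'(t')$, where $t'^N=t-\tau$. Let
$P'$ be the point $t'=0$. For compatible choices of roots, the union of the fields
$k'_{P'}$ is henselian, its value group is divisible by every prime other than $p$, and
the Galois group of its residue field is $\Z_p$. Its absolute Galois group is thus
pro-$p$. For a suitable $N$, we can therefore apply \ref{cut0} over $k'$, and we obtain
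$g'\in k'^*$.

Let $g''\in k^*$ be the norm of $g'$, and set $n=[k':K_1(t)]$, which is prime to $p$. If $v$
is not centered at $P$, all its extensions $v'$ satisfy $v'(t')\le0$, so $g''$ is a $p$th
power in $k_v$. If $v$ is centered at $P$, the local degrees of the extensions with
$v'(t')>0$ add up to $n$. By the projection formula,
$(g'')\cup\vartheta=n\,(g)\cup\vartheta$ over $k_v$. We take $\widetilde g=g\,g''^{-n'}$,
where $nn'\equiv1\bmod p$.
\end{proof}

\subsection{Top-degree classes are symbols}

\begin{theorem}\label{symbols}
Let $\xi_1,\dots,\xi_l\in H^{d+2}(F,\Z/p(d+1))$. There exist $f\in(F^*)^{d+1}$ and
$\chi_1,\dots,\chi_l\in H^1(F,\Z/p)$ such that $\xi_i=\chi_i\cup\{f\}$ for all $i$.
\end{theorem}

\begin{proof}
Lift the $\xi_i$ to $\zeta_i\in T_F$ and choose $f$ as in \ref{unimodular}. Fix $i$, and
write $\xi=\xi_i$ and $\zeta=\zeta_i$. Hypothesis $(H)$ holds with $s=0$, and it is
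preserved by Galois extensions of degree prime to $p$. By the projection formula for
corestriction, it suffices to prove that $\xi$ is a multiple of $\{f\}$ after a sequence of
such extensions. We may therefore assume that $K$ contains a primitive $p$th root of unity
$\rho$, and that we have a function $t$ as in \ref{key}.

Let $U$ be an affine open on which $t$ is regular and the $f_i$ are invertible, and set
$M=H^{d-1}(U_{\ov k},\Z/p)$. For an algebraic extension $L$ of $k$, the Hochschild--Serre
spectral sequence has edge maps
\[
H^{q+d-1}(U_L,\Z/p)\ra H^q(L,M).
\]
They are compatible with cup products by classes of $L$, and bijective for $q=3$. Let
$\vartheta\in H^2(k,M)$ be the image of $\{f\}$. For $h\in L^*$, we thus have
$(h)\cup\vartheta=0$ if and only if $(h)\cup\{f\}=0$ on $U_L$. In particular, $N_P$ can only
grow when $U$ shrinks. Choose $P$ satisfying the conclusions of both \ref{key} and
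\ref{orderone}. Let $\chi$ be the character given by \ref{key}, and shrink $U$ so that
\ref{key} (2) holds.

The reduction of $\chi$ modulo $p$ is the Artin--Schreier class of a function on
$\PP^1_\FF\setminus P$. Lift this function to $a\in k$, regular on $\PP^1_\Ox$ at the points
of $\PP^1_\FF\setminus P$, and set $g=1+(\rho-1)^pa$. After division by $(\rho-1)^p$, the
equation $(1+(\rho-1)X)^p=g$ reduces to $X^p-X=\ov a$. Hence the Kummer class of $g$ is
$\chi\bmod p$ over $k_P$, and also over $F_\nu$ for every flag $\nu$ not centered at $P$. By
\ref{key} (2), we have $g\in N_P$.

Let $\widetilde g$ be given by \ref{cut}. The class $(\widetilde g)\cup\{f\}$ has invariant
zero at the flags centered at $P$, and invariant $\chi(\Frob_\nu)\det\nu(f)\bmod p$ at the
other flags. By \ref{key} (1), it has the same invariants as $\xi$. We conclude from
\ref{hasse} that $\xi=(\widetilde g)\cup\{f\}$.
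\end{proof}

\end{document}
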